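\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ba}{\mathbf a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
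\DeclareMathOperator{\Var}{Var}

\title{\bf Anderson transition and critical bulk statistics\\ for deformed GinUEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complex Ginibre ensemble of variance $\tau/N$ deformed by a normal matrix whose eigenvalues are independent with a planar density $p$. We prove that near a point $z_0$ this model has a sharp localization transition at $\tau_c\sim 1/(\pi p(z_0)\log N)$. Below $\tau_c$ the eigenvalues are Poisson, and each eigenvector keeps the fraction $1-\tau/\tau_c$ of its mass on one site. Above $\tau_c$ the eigenvalues are Ginibre, and the eigenvectors have fractal dimension $1-\tau_c/\tau$. The spectrum therefore has a mobility edge along a level curve of $p$. In a window of relative width $1/\log N$ we find a new one-parameter family of translation-invariant point processes, with correlation functions given by explicit matrix integrals. These processes have level repulsion at short distances and fluctuations of at least Poisson size at large distances. They join the Poisson process to the Ginibre process continuously.
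\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Throughout, $G$ is a square matrix with independent standard complex Gaussian entries, $\E|g_{ij}|^2=1$.

\begin{definition}
The deformed complex Ginibre ensemble (deformed GinUE) with source $X_0\in\C^{N\times N}$ and time $\tau>0$ is
\begin{equation}\label{model}
X=X_0+\sqrt{\tau/N}\,G .
\end{equation}
\end{definition}

Liu and Zhang set out to find all local eigenvalue statistics of \eqref{model}. For fixed $\tau$ and a normal source with finitely many distinct eigenvalues, three classes appear, up to finite-rank effects. They are the Ginibre bulk \cite{Zh}, the Ginibre edge \cite{LZ3}, and a critical edge class, which was proposed in \cite{LZ2} as probably the last one. Each has since been shown to be universal in wider settings: see \cite{MO,ASS} for the bulk, \cite{CCEJ} for the edge and \cite{CEJ} for critical points. The corresponding singularities of the limiting density are classified in \cite{EJ,AK}.

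This list has a single bulk class, and it does not explain how that class is born. Suppose that $X_0$ is normal with i.i.d.\ eigenvalues. At $\tau=0$ the spectrum is locally Poisson and each eigenvector sits on one site. The noise must destroy both features. We determine when this happens and what the spectrum looks like at that moment.

For such a source, \eqref{model} is the non-Hermitian Rosenzweig--Porter model. Its Hermitian version is a standard mean-field model of the Anderson transition. There the transition occurs at $\tau\asymp 1/N$, and Kunz and Shapiro \cite{KS} computed the critical two-point function. For $1/N\ll\tau\ll1$ the eigenvalues have random matrix statistics \cite{LSY} and the eigenvectors are fractal \cite{KKCA,vSW,Be}.

In the non-Hermitian case, De Tomasi and Khaymovich \cite{DK} argued that complex diagonal disorder removes the fractal phase, so that localization holds whenever $\tau$ is a negative power of $N$. Fyodorov \cite{Fy} derived the joint density of one eigenvalue and its eigenvector for a general source, and considered this model among the applications. The bulk theorems quoted above do not reach the transition. In \cite{Zh,ASS} the time is fixed. The small-time theorem of \cite{MO} needs the singular values of $X_0-z_0$ to have positive density at zero, which fails here.

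We show that the transition, and a whole fractal phase with it, occur on the scale $\tau\asymp1/\log N$. Our principal result is the limit in the critical window. It is a new family of \emph{bulk} statistics, independent of the disorder density.

\subsection{Main results}

Let $X_0=\diag(x_1,\dots,x_N)$, where the $x_k$ are i.i.d., independent of $G$, with a bounded continuous density $p$ on $\C$. By unitary invariance this covers normal sources. Fix $z_0$ with $p(z_0)>0$ and let $\tau=\tau_N\to0$. Put
\begin{equation}\label{scale}
\fn=\pi p(z_0)N,\qquad a_k=\sqrt{\fn}\,(x_k-z_0),\qquad s=\pi p(z_0)\tau .
\end{equation}
Then $\sqrt\fn\,(X-z_0)=A+\sqrt s\,G$ with $A=\diag(a_1,\dots,a_N)$. We write $\mathcal X_N$ for the eigenvalue point process of this rescaled matrix. The transition is governed by
\begin{equation}\label{theta}
\theta_N=\frac1s-\E\sum_{k}\frac1{1+|a_k|^2}
=\frac1{\pi p(z_0)}\Big(\frac1\tau-\int\frac{p(x)\,\dd^2x}{|x-z_0|^2+1/\fn}\Big).
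\end{equation}
The expectation in \eqref{theta} is $(1+o(1))\log N$. It equals $\log N+\mathrm{const}+o(1)$ if $p$ is H\"older continuous.

To describe the critical process we need a matrix integral. Let $(a_k)$ be a finite or infinite sequence, let $u>0$ and $\vartheta\in\R$, and let $Z=\diag(z_1,\dots,z_n)$. The integration variables are $n\times n$ matrices: $T$ is strictly upper triangular, $H$ is Hermitian and $Y$ is complex. With $\Lambda=Z+T$, define
\begin{gather*}
M_k=\begin{bmatrix}a_k-Z&-Y^*\\ Y&\bar a_k-Z^*\end{bmatrix},\qquad
B_k=(a_k-\Lambda)(a_k-\Lambda)^*+u-\ii H,\\
h_k=\frac1{|a_k|^2+u},\qquad \omega=\Tr(u-\ii H-YY^*),\qquad
\cW=\Big\langle\det\sum_kW_k^*W_k\otimes M_k^{-1}\Big\rangle .
\end{gather*}
Here $W_k\in\C^{1\times n}$, and $\langle\cdot\rangle$ is evaluated by the complex Wick rule with $\langle W_k^*W_l\rangle=\delta_{kl}B_k^{-1}$. Thus $\cW$ is a fixed polynomial in finitely many sums over $k$. The $k$th term of each sum is a product of $j$ entries of $B_k^{-1}$ and $j$ entries of $M_k^{-1}$, for some $1\le j\le 2n^2$. Set $\Delta(z)=\prod_{i<j}(z_j-z_i)$ and
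\begin{equation}\label{rho}
\rho_n(z)=\frac{|\Delta(z)|^2}{2^n\pi^{n+2n^2}}\iiint\cI\,\dd T\,\dd H\,\dd Y,\qquad
\cI=e^{\vartheta\omega}\,\cW\,\prod_k e^{h_k\omega}\frac{\det M_k}{\det B_k}.
\end{equation}

Sequences are always ordered by modulus. An infinite sequence $\ba=(a_k)$ is \emph{regular} if $1+|a_k|^2\asymp k$. For finite sequences we use the one-sided condition
\begin{equation}\tag{R}\label{R}
1+|a_k|^2\ge k/L\qquad\text{for all }k .
\end{equation}

\begin{theorem}[Deterministic sources]\label{thm:quenched}
Let $\ba$ be regular and $\vartheta\in\R$. There is a unique point process $\cQ_{\ba,\vartheta}$ whose correlation functions are \eqref{rho} with $u=1$. Suppose that the sequences $(a^{(N)}_k)_{k\le N}$ satisfy \eqref{R} with a common $L$, that $a_k^{(N)}\to a_k$ for each $k$, and that
\[
\frac1{s_N}-\sum_{k\le N}\frac1{1+|a_k^{(N)}|^2}\longrightarrow\vartheta .
\]
Then the eigenvalues of $\diag(a^{(N)}_k)+\sqrt{s_N}\,G$ converge in distribution to $\cQ_{\ba,\vartheta}$, and all correlation functions converge locally uniformly.
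\end{theorem}

Now let $\ba$ be a Poisson process of intensity $1/\pi$ on $\C$. Almost surely it is regular, and the limit
\[
\xi(\ba)=\lim_{R\to\infty}\Big(\sum_{|a_k|\le R}\frac1{1+|a_k|^2}-\log(1+R^2)\Big)
\]
exists by martingale convergence. For $\theta\in\R$, let $\cP_\theta$ be the process obtained by sampling first $\ba$ and then $\cQ_{\ba,\theta-\xi(\ba)}$. Let $\cP_{+\infty}$ be the Poisson process of intensity $1/\pi$. Let $\cP_{-\infty}$ be the Ginibre process, which is determinantal with kernel $\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$.

\begin{theorem}[The transition]\label{thm:main}
The following limits hold in distribution.
\begin{itemize}
\item[(i)] If $\theta_N\to+\infty$, then $\mathcal X_N$ converges to the Poisson process $\cP_{+\infty}$.
\item[(ii)] If $\theta_N\to\theta\in\R$, then $\mathcal X_N$ converges to $\cP_\theta$.
\item[(iii)] If $\theta_N\to-\infty$, then $\mathcal X_N$ converges to the Ginibre process $\cP_{-\infty}$.
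\end{itemize}
\end{theorem}

\begin{theorem}[Critical bulk statistics]\label{thm:prop}
The map $\theta\mapsto\cP_\theta$ is weakly continuous on $[-\infty,+\infty]$. For every $\theta\in\R$:
\begin{itemize}
\item[(a)] $\cP_\theta$ is invariant under translations and rotations, and has intensity $1/\pi$;
\item[(b)] its $n$-point function is at most $C_{n,\theta}|\Delta(z)|^2$ when all $|z_i|\le1$;
\item[(c)] for real $f\in C_c^\infty(\C)$,
$\displaystyle\liminf_{R\to\infty}R^{-2}\Var\sum_{\lambda\in\cP_\theta}f(\lambda/R)\ge\frac1\pi\int f^2$.
\end{itemize}
\end{theorem}

By (b), $\cP_\theta$ is not Poisson. By (c), it is not Ginibre, for which this variance stays bounded \cite{RV}.

The eigenvectors change at the same threshold.

\begin{theorem}[Eigenvectors]\label{thm:vec}
Suppose that $\pi p(z_0)\,\tau\log N\to c\in(0,\infty)\setminus\{1\}$. Fix $R\ge1$ and $x\in(0,1)$. The following limits hold in probability, uniformly over the unit right eigenvectors $r$ of $A+\sqrt s\,G$ with eigenvalue in $\{|z|\le R\}$:
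\[
\sum_{k:\,|a_k|^2\le N^x}|r_k|^2\to\big(1-c(1-x)\big)_+,\qquad
\begin{cases}\ \max_k|r_k|^2\to1-c,&c<1,\\[3pt]
\ \dfrac{\log\max_k|r_k|^2}{\log N}\to-\Big(1-\dfrac1c\Big),&c>1.\end{cases}
\]
\end{theorem}

\begin{example}
Let $\tau=\kappa/\log N$. Then the curve $\pi\kappa p(z)=1$ is a mobility edge. For standard complex Gaussian $x_k$ and $\kappa>1$, it is the circle $|z|^2=\log\kappa$. Outside this circle the eigenvalues are Poisson and the eigenvectors have an atom. Inside it the eigenvalues are Ginibre, and the eigenvectors have dimension $1-e^{|z|^2}/\kappa$ in the sense of Theorem \ref{thm:vec}.
\end{example}

\begin{remark}
At criticality $s\sim1/\log N$, so the direct coupling between sites with neighbouring $a_k$ vanishes. They interact through the distant sites, and each dyadic scale of $|a_k|$ contributes equally. The subtraction in \eqref{theta} is analogous to the coupling renormalization for point interactions in the plane \cite{AGHH}. Theorem \ref{thm:quenched} does not require Poisson points. It applies equally to a lattice.
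\end{remark}

\begin{remark}
We treat Gaussian noise only. Continuity shows that the family $\cP_\theta$ contains a continuum of distinct laws, but we do not prove that $\theta\mapsto\cP_\theta$ is injective.
\end{remark}

\subsection{Proof sketch and article structure}

In Section \ref{sec:rep} we prove that \eqref{rho} is exact at finite $N$. As in \cite{LZ1,LZ2}, we combine the partial Schur decomposition with the duality formula for characteristic polynomials. The Gaussian treatment of the spherical integrals follows \cite{MO}. In the critical window no variable concentrates, so there is no saddle point to expand around. We use global bounds instead (Lemmas \ref{lem:dom} and \ref{lem:apriori}).

For $n=1$ the formula becomes a sampling rule for an eigenvalue and its eigenvector (Proposition \ref{prop:one}). This rule controls the localized phase, the large-scale fluctuations and the eigenvectors.

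Section \ref{sec:det} takes limits for deterministic sources, and Section \ref{sec:random} treats random ones. The standard facts (A1)--(A5) that we use are stated in the appendix.

\section{Integral representations and a priori bounds}\label{sec:rep}

\subsection{Notation}

In Sections \ref{sec:rep} and \ref{sec:det}, $A=\diag(a_1,\dots,a_N)$ is deterministic and $\rho^N_n$ is the $n$-point function of $A+\sqrt s\,G$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, and $|D|^2=D^*D$. Volume elements are products of Lebesgue measures over the independent real and complex entries. The eigenvalues of $Y^*Y$ are $y_1,\dots,y_n$. Under \eqref{R}, for $u\ge1$ and $\beta>1$,
\begin{equation}\label{hsum}
\sum_kh_k^\beta\le C_{L,\beta}\,u^{1-\beta}.
\end{equation}

\subsection{Integral representation}

For an operator $A'$ on an $m$-dimensional space, define a measure on the unit sphere by
\[
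\kappa_{A',z}(\dd v)=\pi^{-1}(\pi s)^{-m}\,\delta(\|v\|^2-1)\,e^{-\|(A'-z)v\|^2/s}\,\dd v .
\]
For orthonormal $v_1,\dots,v_n$, let $A_j$ be the compression of $A$ to $\{v_1,\dots,v_j\}^\perp$. Applying (A1) $n$ times gives
\begin{equation}\label{seq}
\rho_n^N(z)=|\Delta(z)|^2\int\cF\,\prod_{j=1}^n\kappa_{A_{j-1},z_j}(\dd v_j),\qquad
\cF=\E\prod_{i=1}^n\big|\det(A_n+\sqrt s\,G-z_i)\big|^2 .
\end{equation}

\begin{proposition}\label{prop:exact}
For $N\ge N_0(n)$ and every $u>0$, the function $\rho_n^N$ is given by \eqref{rho} with $\vartheta=1/s-\sum_kh_k$.
\end{proposition}

\begin{proof}
Let $V=(v_1,\dots,v_n)$. Then
\[
\|AV-V\Lambda\|^2=\sum_j\|(A_{j-1}-z_j)v_j\|^2+\sum_{i<j}|v_i^*Av_j-T_{ij}|^2 .
\]
Insert the Gaussian integral over $T$ in \eqref{seq}, and put $V=\sqrt s\,W$, where $W$ has rows $W_k$. This gives
\[
\rho_n^N=\frac{|\Delta|^2}{\pi^ns^{n^2}}\int\dd T\int\frac{\dd W}{\pi^{nN}}\,\delta(W^*W-1/s)\,e^{-\sum_k\|W_k(a_k-\Lambda)\|^2}\,\cF .
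\]
The matrix in the duality formula (A2) for $\cF$ is the compression of $\bigoplus_kM_k$ to $(\operatorname{Ran}V)^\perp\otimes\C^{2n}$. By (A3), its determinant is $s^{2n^2}\prod_k\det M_k\cdot\det\sum_kW_k^*W_k\otimes M_k^{-1}$. The powers of $s$ cancel. On the constraint we may multiply by $e^{nu/s-u\|W\|^2}=1$. Hence
\begin{multline}\label{preFourier}
\rho_n^N=\frac{|\Delta|^2}{\pi^{n+n^2}}\iint\dd T\,\dd Y\,e^{(nu-\Tr YY^*)/s}\prod_k\det M_k\\
\times\int\frac{\dd W}{\pi^{nN}}\,\delta(W^*W-1/s)\,e^{-\sum_k\|W_k(a_k-\Lambda)\|^2-u\|W\|^2}\det\sum_kW_k^*W_k\otimes M_k^{-1}.
\end{multline}
Now use $\delta(S)=2^{-n}\pi^{-n^2}\int e^{\ii\Tr HS}\dd H$. The Gaussian integral over $W$ equals $\cW/\prod_k\det B_k$, and \eqref{rho} follows. For $N\ge N_0(n)$ all integrals converge absolutely, by Lemma \ref{lem:dom}(a) below with $m=N$. This justifies the Fourier inversion.
\end{proof}

\subsection{One eigenvalue and its eigenvector}

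Let $g_k$ be independent standard complex Gaussians, put $e_k=|g_k|^2$, and define
\[
\Xi_y(z)=\sum_k\frac{e_k}{|a_k-z|^2+y},\qquad \mathcal V(z)=\int_0^\infty\big(\Xi_y(z)-1/s\big)_+\,\dd y .
\]
Let $u(z)$ be the positive root $y$ of $\Xi_y(z)=1/s$, and set $u(z)=0$ if there is none. With $\eta_k=(|a_k-z|^2+u(z))^{-1}$, put
\[
\varrho(z)=\frac{\mathbf 1_{u(z)>0}}\pi\Big(u(z)\sum_ke_k\eta_k^2+\frac{|\sum_ke_k(a_k-z)\eta_k^2|^2}{\sum_ke_k\eta_k^2}\Big),\qquad
r(z)=\big(\sqrt{s\eta_k}\,g_k\big)_{k\le N}.
\]
The expression for $\varrho$ is the large-$N$ density formula of Bordenave, Caputo and Chafa\"\i\ \cite{BCC}, with the weight of each $a_k$ replaced by $e_k$. After averaging over these weights it is exact at finite $N$. Other exact forms of the one-point law were found in \cite{HP,Fy}.

\begin{proposition}\label{prop:one}
Let $(\lambda_j,r^{(j)})$ be the eigenvalues and unit right eigenvectors of $A+\sqrt s\,G$. If $\phi(z,r)\ge0$ does not depend on the phase of $r$, then
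\begin{equation}\label{palm}
\E\sum_j\phi(\lambda_j,r^{(j)})=\E_g\int\varrho(z)\,\phi(z,r(z))\,\dd^2z .
\end{equation}
Moreover, in the sense of distributions,
\begin{equation}\label{lap}
\varrho=\sum_ke_k\delta_{a_k}+\frac1\pi\partial\bar\partial\mathcal V,\qquad
\rho_1^N=\sum_k\delta_{a_k}+\frac1\pi\partial\bar\partial\,\E_g\mathcal V .
\end{equation}
\end{proposition}

\begin{proof}
Take $n=1$ in \eqref{preFourier} and keep the factor $\phi(z,\sqrt s\,W)$, as (A1) allows. For each $Y$ we are free to choose $u=y:=|Y|^2$. The first exponential then equals one, and $\prod_k\det M_k$ normalizes the Gaussian weight of $W$. So we may write $W_k=g_k\eta_k^{1/2}$, with $\eta_k$ evaluated at $y$. The density at $z$ becomes
\[
\frac1\pi\,\E_g\int_0^\infty\delta(\Xi_y-1/s)\Big(y\Big(\sum_ke_k\eta_k^2\Big)^2+\Big|\sum_ke_k(a_k-z)\eta_k^2\Big|^2\Big)\phi\,\dd y .
\]
Since $\partial_y\Xi_y=-\sum_ke_k\eta_k^2$, integration in $y$ gives \eqref{palm}.

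By concavity in $y$,
\[
\Phi(z):=\max_{y\ge0}\Big[\sum_ke_k\log(|a_k-z|^2+y)-\frac ys\Big]=\sum_ke_k\log|a_k-z|^2+\mathcal V(z),
\]
and the maximizer is $u(z)$. Locally, $u$ is the positive part of a smooth function. Hence $\partial\Phi=\sum_ke_k(\bar z-\bar a_k)\eta_k$ is locally Lipschitz, and $\bar\partial\partial\Phi$ can be computed pointwise almost everywhere.

On $\{u>0\}$ we have $\bar\partial u=\sum_k e_k(a_k-z)\eta_k^2/\sum_k e_k\eta_k^2$, which gives $\bar\partial\partial\Phi=\pi\varrho$. In the interior of $\{u=0\}$ the function $\Phi$ is harmonic. The remaining set lies in an algebraic curve. This proves \eqref{lap}.
\end{proof}

\subsection{Domination lemmas}

Put $\Pi_k=\prod_i(|a_k-z_i|^2+u)$. We split the finite-$N$ integrand as $\cI=F\cdot J\cdot\cW$, where
\[
F=e^{(nu-\Tr YY^*)/s}\prod_k\frac{\det M_k}{\Pi_k},\qquad J=e^{-\ii\Tr H/s}\prod_k\frac{\Pi_k}{\det B_k}.
\]
Fix $R\ge1$ with all $|z_i|\le R$. Call an index $k$ \emph{near} if $|a_k|\le2R$, and \emph{far} otherwise.

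\begin{lemma}\label{lem:dom}
Let $u\ge1$. The constants below depend only on $n,R,b,L$.
\begin{itemize}
\item[(a)] We have $\|B_k^{-1}\|\le C(1+\|T\|^2/u)\,h_k$. If at least $m$ indices satisfy $|a_k|^2\le bu$, then
\[
|J|\le\Big(1+\frac{c\|T\|^2}u\Big)^{-m}\Big(1+\frac{c\|H\|^2}{(u+\|T\|^2)^2}\Big)^{-m/2}.
\]
This also holds for $0<u<1$, with constants depending on $u$.
\item[(b)] Under \eqref{R},
\[
|F\cW|\le C\big(u+\|Y\|^2+\|T\|^2\big)^C\exp\Big(C\sqrt{u+\|Y\|^2}+\sum_j\varphi(y_j)\Big),
\]
where
\[
\varphi(y)=-(y-u)\Big(\vartheta+\sum_{\rm near}h_k\Big)+\sum_{\rm far}\big[\log(1+h_k(y-u))-h_k(y-u)\big].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\tilde B_k=(a_k-\Lambda)(a_k-\Lambda)^*+u$, the Hermitian part of $B_k$. Its least eigenvalue is at least $(|a_k|-\|\Lambda\|)_+^2+u$, which gives the bound on $B_k^{-1}$.

By the Cauchy--Binet formula, $\det\tilde B_k$ is the sum over $j$ of $u^{n-j}$ times the squared moduli of all $j\times j$ minors of the triangular matrix $a_k-\Lambda$. The principal minors contribute $\Pi_k$. Keeping also the off-diagonal $1\times1$ minors, we get
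\[
\det\tilde B_k\ge\Pi_k+u^{n-1}\|T\|^2 .
\]
Moreover,
\[
\frac{|\det B_k|^2}{(\det\tilde B_k)^2}\ge1+\big\|\tilde B_k^{-1/2}H\tilde B_k^{-1/2}\big\|^2\ge1+\frac{\|H\|^2}{\|\tilde B_k\|_\op^{2}} .
\]
So every factor of $J$ has modulus at most one. For the $m$ chosen indices we have $\Pi_k\le Cu^n$ and $\|\tilde B_k\|_\op\le C(u+\|T\|^2)$, and (a) follows.

(b) When $Z=0$, the singular values of $M_k$ are $(|a_k|^2+y_j)^{1/2}$. Thus, in general,
\begin{equation}\label{Minv}
\sigma_{\min}(M_k)\ge\big(|a_k|^2+\min_jy_j\big)^{1/2}-R .
\end{equation}
For far $k$ we have
\[
\det M_k=\prod_i|a_k-z_i|^2\,\det\big(1+(\bar a_k-Z^*)^{-1}Y(a_k-Z)^{-1}Y^*\big).
\]
By (A4),
\[
\frac{|\det M_k|}{\Pi_k}\le\prod_j\frac{1+y_j/(|a_k|-R)^2}{1+u/(|a_k|+R)^2}
\le\prod_j\big(1+h_k(y_j-u)\big)\,e^{C\epsilon_k(y_j)+C\epsilon_k(u)},
\]
where $\epsilon_k(y)=y/\big(|a_k|(|a_k|^2+y)\big)$. By \eqref{R}, $\sum_{\rm far}\epsilon_k(y)\le C\sqrt y$. This gives the exponential factor.

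There are boundedly many near indices, and $\Pi_k\ge1$. By the Schur complement formula,
\begin{equation}\label{border}
\prod_{\rm near}\det M_k\cdot\det\sum_kW_k^*W_k\otimes M_k^{-1}
=\det\begin{bmatrix}\bigoplus_{\rm near}M_k&-(W_k\otimes I)_{\rm near}\\[2pt]
(W_k^*\otimes I)_{\rm near}&\sum_{\rm far}W_k^*W_k\otimes M_k^{-1}\end{bmatrix}.
\end{equation}
The right side contains no inverse of a near block. By (a) and \eqref{Minv}, $\sum_{\rm far}\|B_k^{-1}\|\,\|M_k^{-1}\|\le C(1+\|T\|^2)$. So the Wick contraction of \eqref{border} is bounded by the polynomial factor in (b).
\end{proof}

The next bound is explicit in both $n$ and the source. Define
\[
\psi_z(y)=\frac1s-\sum_k\frac1{|a_k-z|^2+y},\qquad S_z(y)=\sum_k\frac1{(|a_k-z|^2+y)^{3/2}} .
\]

\begin{lemma}\label{lem:apriori}
Let $u\ge1$ satisfy $\psi_{z_i}(u)>1$ for all $i$. Put
\[
\cE=n+u\max_i\psi_{z_i}(u)+u^{3/2}\max_iS_{z_i}(u),\qquad d=(|a_n|+R)^2 .
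\]
Then
\[
\rho_n^N(z)\le|\Delta(z)|^2\,e^{3n\cE}\,(d+u)^n\Big(1+\frac{2n}u\Big)^{n^2}\Big(\frac{8n}{u^{3/2}}\Big)^{n(n+1)}.
\]
\end{lemma}

\begin{proof}
We use \eqref{seq}. Let $P_j(z,y)=\det(|A_j-z|^2+y)$.

\textbf{Step 1: the factor $\cF$.} The function $y\mapsto\log P_n(z_i,y)-y/s$ is concave. By interlacing (A4), its derivative differs from $-\psi_{z_i}(y)$ by at most $n/y$. The derivative is therefore at most $n/y-1$ for $y\ge u$, and at least $-\psi_{z_i}(u)-n/u$ for $y\le u$. Since $u\le\cE$, it follows that
\[
e^{-y/s}P_n(z_i,y)\le e^{2\cE}(1+y/u)^ne^{-y}\cdot e^{-u/s}P_n(z_i,u)\qquad(y\ge0).
\]
By (A2) with a scalar $Z$,
\[
\E|\det(A_n+\sqrt s\,G-z_i)|^{2n}=(\pi s)^{-n^2}\int\prod_le^{-y_l/s}P_n(z_i,y_l)\,\dd Y .
\]
We have $\prod_l(1+y_l/u)^n\le(1+\|Y\|^2/(nu))^{n^2}$. For a standard Gaussian $Y$, the $L^{n^2}$ norm of $\|Y\|^2$ is at most $2n^2$. H\"older's inequality now gives
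\begin{equation}\label{Fbound}
\cF\le s^{-n^2}e^{2n\cE}(1+2n/u)^{n^2}\prod_ie^{-u/s}P_n(z_i,u).
\end{equation}

\textbf{Step 2: one compression.} Fix $v_1,\dots,v_{j-1}$. Write $D_i=A_{j-1}-z_i$ and
\[
\Gamma_i=(D_i^*D_i+u)^{-1},\qquad \tilde\Gamma_i=(D_iD_i^*+u)^{-1}.
\]
Let $w$ be a centred complex Gaussian vector with covariance $\Gamma_j$. Then
\begin{equation}\label{kappa}
\int f\,\dd\kappa_{A_{j-1},z_j}=\frac{e^{u/s}}{\pi s\,P_{j-1}(z_j,u)}\,\E\big[\delta(\|w\|^2-1/s)\,f(\sqrt s\,w)\big].
\end{equation}
Apply (A3) to $\left[\begin{smallmatrix}\sqrt u&D_i\\-D_i^*&\sqrt u\end{smallmatrix}\right]$. For $v_j=\sqrt s\,w$ we obtain
\[
b_{ij}:=\frac{P_j(z_i,u)}{P_{j-1}(z_i,u)}=s^2\Big(u\,(w^*\Gamma_iw)(w^*\tilde\Gamma_iw)+|w^*\Gamma_iD_i^*w|^2\Big).
\]
Each term in the bracket is at most $(w^*\Gamma_i^{1/2}w)(w^*\tilde\Gamma_i^{1/2}w)$. By the arithmetic--geometric mean inequality,
\[
\prod_{i\le j}b_{ij}\le s^{2j}(w^*Qw)^{2j},\qquad Q=\frac1j\sum_{i\le j}\big(\Gamma_i^{1/2}+\tilde\Gamma_i^{1/2}\big).
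\]

Put $\alpha=u^{3/2}/4$, so that $\alpha\|\Gamma_j^{1/2}Q\Gamma_j^{1/2}\|_\op\le1/2$. By H\"older's inequality for Schatten norms and interlacing,
\[
2\alpha\Tr\Gamma_jQ\le u^{3/2}\max_i\Tr\Gamma_i^{3/2}\le\cE .
\]
Hence the tilt $e^{\alpha w^*Qw}$ has mean at most $e^\cE$. It turns $w$ into a Gaussian vector with covariance at least $\Gamma_j$. The squared norm of that vector is a sum of independent exponentials. Its density is at most $1/\|\Gamma_j\|_\op$, which is at most $d+u$ by interlacing. Since $x^{2j}\le(2j/\alpha)^{2j}e^{\alpha x}$, we get
\begin{equation}\label{onestep}
\E\Big[\delta(\|w\|^2-1/s)\prod_{i\le j}b_{ij}\Big]\le s^{2j}\,(8n/u^{3/2})^{2j}\,e^\cE\,(d+u).
\end{equation}

\textbf{Step 3: conclusion.} Insert \eqref{Fbound} and \eqref{kappa} in \eqref{seq}. The determinants combine into
\[
\prod_i\frac{P_n(z_i,u)}{P_{i-1}(z_i,u)}=\prod_j\prod_{i\le j}b_{ij}.
\]
Apply \eqref{onestep} for $j=n,\dots,1$. The total power of $s$ is $-n^2-n+n(n+1)=0$, and the lemma follows.
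\end{proof}

\section{Limits for deterministic sources}\label{sec:det}

\subsection{Proof of Theorem \ref{thm:quenched}}

Take $u=1$ in Proposition \ref{prop:exact}. Then its parameter $\vartheta_N$ tends to $\vartheta$.

\textbf{Step 1: the integrand.} Let $(z,T,H,Y)$ range over a compact set. For large $|a_k|$, factor $\prod_i|a_k-z_i|^2$ out of both $\det M_k$ and $\det B_k$. This gives
\[
\log\frac{\det M_k}{\det B_k}=-h_k\omega+O(|a_k|^{-3}).
\]
The $k$th terms of the sums in $\cW$ are also $O(|a_k|^{-3})$. By \eqref{R}, $\sum_{k>K}|a_k|^{-3}=O(K^{-1/2})$ uniformly in $N$. So the infinite product and the sums in \eqref{rho} converge. Using \eqref{border} for the near indices, we see that the finite-$N$ integrands converge locally uniformly to the infinite one.

\textbf{Step 2: domination.} Fix $m$. For large $N$, Lemma \ref{lem:dom}(a) gives
\begin{equation}\label{Jdom}
|J|\le C_m(1+\|T\|^2)^{-m}\Big(1+\frac{\|H\|^2}{(1+\|T\|^2)^2}\Big)^{-m}.
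\end{equation}
If $m$ is large, the right side stays integrable after multiplication by a given polynomial in $T$.

Since $\ba$ is regular, $\sum_kh_k=\infty$. Choose $K$ with $\vartheta+\sum_{k\le K}h_k>2$. Every bracket in the definition of $\varphi$ is nonpositive, so we may drop those with $k>K$. This gives $\varphi(y)\le C-y$ for large $N$. By Lemma \ref{lem:dom}(b) and dominated convergence, $\rho_n^N\to\rho_n$ locally uniformly.

\textbf{Step 3: the point process.} The functions $\psi_z$ and $S_z$ converge as $N\to\infty$. The limit of $\psi_z(y)$ is
\[
\vartheta+\sum_k\Big(\frac1{|a_k|^2+1}-\frac1{|a_k-z|^2+y}\Big).
\]
So Lemma \ref{lem:apriori} holds for $\rho_n$. By regularity, $\psi_z(y)\asymp\log y$ and $y^{3/2}S_z(y)\le Cy$ for large $y$ and $|z|\le R$. Apply the lemma with $u=n^{9/10}$ and $n$ large. Then $\cE\le Cn$ and $d\le Cn$, so
\[
\sup_{|z_i|\le R}\rho_n(z)\le e^{Cn^2}n^{-n^2/4}.
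\]
Thus the moments of each compactly supported linear statistic converge, and the limiting moments have an entire exponential generating function. The method of moments gives convergence in distribution to a process that is determined by the $\rho_n$.

Existence for a given pair $(\ba,\vartheta)$ follows by taking $a_k^{(N)}=a_k$ and $1/s_N=\vartheta+\sum_{k\le N}h_k$. \qed

\subsection{The Ginibre limit}

\begin{proposition}\label{prop:gin}
Assume \eqref{R} with a common $L$. Suppose that the equation $\sum_k(|a_k|^2+u)^{-1}=1/s$ has a root $u=u_N\to\infty$, and that $u^{-1}\sum_k\delta_{a_k/\sqrt u}\to\pi^{-1}\dd^2a$ vaguely. Then, locally uniformly,
\[
\rho_n^N(z)\to\pi^{-n}e^{-\sum_i|z_i|^2}\det\big(e^{z_i\bar z_j}\big).
\]
\end{proposition}

\begin{proof}
Use this $u$ in Proposition \ref{prop:exact}, so that $\vartheta=0$. The hypotheses give
\begin{equation}\label{lln}
u\sum_kh_k^2\to1,\qquad\sqrt u\sum_ka_kh_k^2\to0,\qquad\#\{k\text{ far}:|a_k|^2\le u\}\ge u/2 .
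\end{equation}
Put $H=\sqrt u\,\hat H$ and $Y=U(u+\sqrt u\,K)^{1/2}$, with $U$ unitary and $K$ Hermitian. By (A5),
\[
\dd H\,\dd Y=u^{n^2}\,\frac{\pi^{n(n+1)/2}}{\prod_{j<n}j!}\,\dd\hat H\,\dd K\,\dd U .
\]

\textbf{Step 1: Taylor expansion.} With $Z'=Y^{-1}Z^*Y$ we have
\[
\det M_k=\det\big((a_k-Z)(\bar a_k-Z')+Y^*Y\big).
\]
Let $h=(|a|^2+u)^{-1}$, and let $P$, $P'$ and $E/\sqrt u$ be bounded matrices. Expanding to second order,
\begin{multline}\label{taylor}
\log\det\big((a-P)(\bar a-P')+u+E\big)=\ell_a+h\Tr E+uh^2\Tr PP'\\
-\tfrac12h^2\Tr E^2+h^2\Tr E(\bar aP+aP')+O(h^{3/2}),
\end{multline}
where
\[
\ell_a=-n\log h-h\Tr(\bar aP+aP')-\tfrac12h^2\Tr(\bar a^2P^2+a^2P'^2).
\]
The term $\ell_a$ depends only on the spectra of $P$ and $P'$. So it is the same for the three triples
\[
(P,P',E)=(Z,Z',\sqrt u\,K),\qquad(\Lambda,\Lambda^*,-\ii\sqrt u\,\hat H),\qquad(Z,Z^*,0),
\]
which give $\det M_k$, $\det B_k$ and $\Pi_k$. Since $\sum_kh_k=1/s$, the terms $h\Tr E$ cancel the exponential prefactors of $F$ and $J$. By \eqref{hsum} and \eqref{lln}, locally uniformly,
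\[
FJ\to\exp\Big(\Tr ZU^*Z^*U-\|Z\|^2-\|T\|^2-\tfrac12\|K\|^2-\tfrac12\|\hat H\|^2\Big).
\]

\textbf{Step 2: the Wick factor.} On compact sets, $B_k^{-1}=h_k+O(h_k^{3/2})$ and
\[
M_k^{-1}=h_k\begin{bmatrix}\bar a_k&\sqrt u\,U^*\\-\sqrt u\,U&a_k\end{bmatrix}+O(h_k).
\]
Hence $\sqrt u\sum_kB_k^{-1}\otimes M_k^{-1}\to I\otimes\left[\begin{smallmatrix}0&U^*\\-U&0\end{smallmatrix}\right]$, and this limit has determinant one. A Wick cycle through $j\ge2$ factors contributes $O(\sum_kh_k^{3j/2})=o(u^{-j/2})$. Therefore $u^{n^2}\cW\to1$.

\textbf{Step 3: domination.} By \eqref{lln} and Lemma \ref{lem:dom}(a), the bound \eqref{Jdom} holds with $\hat H$ in place of $H$, for every $m$ and all large $N$. Also, by \eqref{lln},
\begin{equation}\label{concave}
\sum_{\rm far}\big[\log(1+h_k(y-u))-h_k(y-u)\big]\le-c\,\frac{(y-u)^2}{u+y}.
\end{equation}
If some $y_j\notin[u/2,2u]$, then $\sum_j\varphi(y_j)\le C-c(u+\|Y\|^2)$. By Lemma \ref{lem:dom}(b), this region contributes $O(e^{-cu})$.

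Suppose now that all $y_j\in[u/2,2u]$. Then $Z'$ is bounded, and
\[
(|a_k|^2+Y^*Y)^{-1}=h_k+O\big(h_k^2\sqrt u\,\|K\|\big).
\]
Factor out $|a_k|^2+Y^*Y$ and expand as in \eqref{taylor}. We obtain
\[
\log\frac{\det M_k}{\Pi_k}=\sum_j\log\big(1+h_k(y_j-u)\big)+O\big(uh_k^2+h_k^{3/2}(1+\sqrt u\,\|K\|)\big).
\]
By \eqref{hsum} and \eqref{concave}, $|F|\le\exp\big(C(1+\|K\|)-c\|K\|^2\big)$. By \eqref{Minv}, $\|M_k^{-1}\|\le Ch_k^{1/2}$ for all $k$. With Lemma \ref{lem:dom}(a) this gives $u^{n^2}|\cW|\le C(1+\|T\|^2)^{2n^2}$. So dominated convergence applies.

\textbf{Step 4: the matrix integrals.} The $T$ integral equals $\pi^{n(n-1)/2}$. The $K$ and $\hat H$ integrals each equal $(2\pi)^{n/2}\pi^{n(n-1)/2}$. Thus
\[
\rho_n^N\to\frac{|\Delta(z)|^2\,e^{-\|Z\|^2}}{\pi^n\prod_{j<n}j!}\int e^{\Tr ZU^*Z^*U}\,\dd U .
\]
As in \cite{MO,Zh}, the Harish-Chandra--Itzykson--Zuber formula (A5) finishes the proof.
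\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:prop} and \ref{thm:vec}}\label{sec:random}

\subsection{Estimates for the random source}

The points \eqref{scale} are i.i.d.\ with intensity $p_N/\pi$, where $p_N(a)=p(z_0+a/\sqrt\fn)/p(z_0)$. We have $p_N\le C_0$, and $p_N\to1$ locally uniformly. In particular,
\begin{equation}\label{var}
\Var\sum_kf(a_k)\le\frac{C_0}\pi\int f^2,\qquad\Var\sum_ke_kf(a_k)\le\frac{2C_0}\pi\int f^2 .
\end{equation}
Chebyshev's inequality on dyadic discs shows that the least constant $L_N$ in \eqref{R} is tight.

The function $\gamma_N(y,z)=1/s-\E\,\Xi_y(z)$ is increasing in $y$. By dominated convergence, for fixed $y>0$ and locally uniformly in $z$,
\begin{equation}\label{gamma}
\gamma_N(y,z)=\theta_N+\log y+o(1).
\end{equation}

\begin{lemma}\label{lem:V}
If $\theta_N\to\theta\in\R$, there is a constant $C_\theta$ such that $\limsup_N\sup_{|z|\le R}\E\mathcal V(z)\le C_\theta$ for all $R$. If $\theta_N\to+\infty$, then $\E\mathcal V\to0$ locally uniformly.
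\end{lemma}

\begin{proof}
For $0\le t\le1/2$ we have $\E e^{te_k}\le1+t+2t^2$. Hence $\E e^{y\Xi_y/2}\le\exp\big(\frac y2(\E\,\Xi_y+C_0)\big)$, and
\begin{equation}\label{chernoff}
\E(\Xi_y-1/s)_+\le\frac2y\exp\Big(-\frac y2\big(\gamma_N(y,z)-C_0\big)\Big).
\end{equation}
By \eqref{gamma} there is $y_0\ge1$, independent of $R$, with $\gamma_N(y_0,z)\ge C_0+2$ for $|z|\le R$ and large $N$.

For $y\ge y_0$, the left side of \eqref{chernoff} is then at most $2e^{-y}$. For $y\le y_0$, it is at most
\[
\E(\Xi_y-\Xi_{y_0})+2\le C_0\log(y_0/y)+2 .
\]
This integrable bound proves the first claim. If $\theta_N\to+\infty$, the right side of \eqref{chernoff} tends to zero for each $y$. The second claim follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{(i) The Poisson phase.} Condition on $A$. Let $B(t)$, $0\le t\le s$, be a complex matrix Brownian motion with $B(s)=\sqrt s\,G$. We use the martingale property of the eigenvalues; see \cite[Appendix A]{BD}.

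The discriminant of $A+B(t)$ is a conformal martingale with a nonzero starting value, so it never vanishes. The eigenvalues $\lambda_j(t)$, labelled by $\lambda_j(0)=a_j$, are then locally holomorphic functions of the entries. They are bounded by $\|A+B(t)\|$. So they are conformal $L^2$ martingales, and
\[
\mu(E)=\E_B\sum_j\int_0^s\mathbf 1_E(\lambda_j)\,\dd\langle\lambda_j,\bar\lambda_j\rangle
\]
is a finite measure on $\C$.

By It\^o's formula, $\partial\bar\partial\mu=\rho_1^N-\sum_k\delta_{a_k}$. Comparing with \eqref{lap}, we see that $\mu-\pi^{-1}\E_g\mathcal V$ is harmonic. It also has finite total variation. Indeed, with $\bar e=\sum_ke_k$, the function $\mathcal V$ vanishes at distance more than $\sqrt{s\bar e}$ from $\{a_k\}$, and
\[
\mathcal V(z)\le\sum_ke_k\log\big(1+s\bar e/|a_k-z|^2\big).
\]
An integrable harmonic function on $\C$ vanishes, so $\mu=\pi^{-1}\E_g\mathcal V$.

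Let $f\in C_c^2(\C)$ and $\varepsilon>0$. Apply Chebyshev's inequality to the martingale part of $f(\lambda_j(t))$, and Markov's inequality to its drift. After averaging over $A$, Lemma \ref{lem:V} gives
\[
\sum_j\Pp\big(|f(\lambda_j(s))-f(a_j)|>\varepsilon\big)\le C_{f,\varepsilon}\int_{\operatorname{supp}f}\E\mathcal V\longrightarrow0 .
\]
Use this for $f=\chi$ and $f=z\chi$, where $\chi=1$ on a given disc. With probability tending to one, $|\lambda_j(s)-a_j|\le C\varepsilon$ for every $j$ such that $a_j$ or $\lambda_j(s)$ lies in that disc. Since $\{a_k\}$ converges to $\cP_{+\infty}$, so does $\mathcal X_N$.

\medskip
\textbf{(ii) The critical window.} Let $\xi_N$ be the sum $\sum_k(1+|a_k|^2)^{-1}$ minus its mean. By \eqref{var}, its part with $|a_k|>R$ has variance at most $C_0/R^2$. Hence $((a_k),\xi_N)$ converges in distribution to $(\ba,\xi(\ba))$, with $\ba$ Poisson.

Given any subsequence, pass to a further one along which $L_N$ converges jointly with these variables. By the Skorokhod representation we may assume almost sure convergence. Then
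\[
\frac1s-\sum_k\frac1{1+|a_k|^2}=\theta_N-\xi_N\longrightarrow\theta-\xi(\ba).
\]
Theorem \ref{thm:quenched} applies almost surely, and bounded convergence gives (ii).

\medskip
\textbf{(iii) The Ginibre phase.} Define $\bar u$ by $\gamma_N(\bar u,0)=0$. By \eqref{gamma}, $\bar u\to\infty$. Since $1/s\le N/\bar u$, we also have $\bar u/N\to0$. Thus $p_N(\sqrt{\bar u}\,a)\to1$ locally uniformly. By \eqref{var}, $\bar u^{-1}\sum_k\delta_{a_k/\sqrt{\bar u}}\to\pi^{-1}\dd^2a$ in probability.

For fixed $t>0$, the sum $\sum_k(|a_k|^2+t\bar u)^{-1}$ has mean $1/s-\log t+o(1)$ and variance $O(1/\bar u)$. So the root $u$ in Proposition \ref{prop:gin} satisfies $u/\bar u\to1$ in probability.

Pass to almost surely convergent versions as in (ii), and apply Proposition \ref{prop:gin}. The Ginibre process is determined by its correlation functions, so (iii) follows. \qed

\subsection{Proof of Theorem \ref{thm:prop}}

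\textbf{Continuity.} Let $\theta^{(m)}\in\R$ tend to $\theta\in[-\infty,+\infty]$. By Theorem \ref{thm:main}(ii), we can choose $N_m\uparrow\infty$ and $\tau_{N_m}\le1/m$ such that $\theta_{N_m}=\theta^{(m)}$ and the law of $\mathcal X_{N_m}$ is within $1/m$ of $\cP_{\theta^{(m)}}$. Here distance is measured in any metric for weak convergence. By Theorem \ref{thm:main}, $\mathcal X_{N_m}\to\cP_\theta$. Hence $\cP_{\theta^{(m)}}\to\cP_\theta$.

\medskip
\textbf{Parts (a) and (c).} The proof of Theorem \ref{thm:main}(ii) used only that $p_N$ is bounded and tends to one locally uniformly. A fixed translation or rotation of the $a_k$ preserves these properties. By \eqref{gamma}, it changes $\theta_N$ by $o(1)$. The law of $G$ is invariant under multiplication by a phase. This proves the invariance in (a).

Let $f_R=f(\cdot/R)$, and let $m_R(\ba)$ be the conditional mean of $\sum_\lambda f_R(\lambda)$ given $\ba$. By \eqref{lap}, Lemma \ref{lem:V} and Fatou's lemma,
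\[
\E\Big|m_R(\ba)-\sum_kf_R(a_k)\Big|\le\frac{C_\theta}\pi\int|\partial\bar\partial f_R|=\frac{C_\theta}\pi\int|\partial\bar\partial f| .
\]
Dividing by $R^2$ shows that the intensity is $1/\pi$. By the central limit theorem for the Poisson process, $R^{-1}\big(m_R-\pi^{-1}\int f_R\big)$ converges to a centred Gaussian of variance $\pi^{-1}\int f^2$. Variance is lower semicontinuous under weak convergence, and $\Var\sum_\lambda f_R(\lambda)\ge\Var m_R$. This proves (c).

\medskip
\textbf{Part (b).} We average the limiting form of Lemma \ref{lem:apriori} over the Poisson process $\ba$. In the limit, $\psi_0(y)=\theta+\log y-\xi_y$, where $\xi_y$ is the compensated sum of $(|a_k|^2+y)^{-1}$. For $|z|\le1$ and $y\ge1$,
\[
|\psi_z(y)-\psi_0(y)|\le C_1S_0(y),\qquad S_z(y)\le C_1S_0(y).
\]
Let $u$ be the least positive integer with $\psi_0(u)-C_1S_0(u)>1$.

The summands of $m\xi_m$ and of $m^{3/2}S_0(m)$ are bounded by one. So the exponential formula for Poisson processes gives, for every $t>0$ and every integer $m\ge1$,
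\begin{equation}\label{expmom}
\E\exp\big(tm|\xi_m|+tm^{3/2}S_0(m)\big)\le e^{C_tm}.
\end{equation}
By Markov's inequality, $\Pp(u>m)\le e^{-m\log m+Cm}$.

On the event $\{u=m\}$ with $m\ge2$, minimality gives
\[
\psi_0(m)\le\psi_0(m-1)+2S_0(m)\le1+CS_0(m).
\]
Hence $\cE\le C(m+m^{3/2}S_0(m))$ there. On $\{u=1\}$ we have $\cE\le C(1+|\xi_1|+S_0(1))$. Use \eqref{expmom} and the Cauchy--Schwarz inequality, and sum over $m$. This shows that $\cE$ has all exponential moments, uniformly in $|z_i|\le1$. The variables $d$ and $u$ have all moments. Taking expectations in Lemma \ref{lem:apriori} proves (b). \qed

\subsection{Proof of Theorem \ref{thm:vec}}

Let $\mathbb D=\{|z|\le R\}$. We have $1/s=(1/c+o(1))\log N$. Thus $\theta_N\to+\infty$ if $c<1$, and $\theta_N\to-\infty$ if $c>1$.

\textbf{Step 1: the model vectors.} We first prove the stated limits for the vectors $r(z)$ of Proposition \ref{prop:one}, uniformly over $z\in\mathbb D$ with $u(z)>0$. Recall that $|r_k(z)|^2=se_k\eta_k$.

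Fix $\beta\in[0,1)$. By \eqref{var} and the continuity of $p$, in probability,
\begin{equation}\label{logsum}
\sum_{4R^2<|a_k|^2\le N^x}\frac{e_k}{|a_k-z|^2+N^\beta}=\big((x-\beta)_++o(1)\big)\log N .
\end{equation}
Without the upper cutoff, \eqref{logsum} holds with $x=1$. The estimate is uniform in $z\in\mathbb D$, because changing $z$ alters the sum by at most $C\sum_{|a_k|>2R}e_k|a_k|^{-3}$, which is tight. For the same reason, when $\beta=0$ we may replace $N^\beta$ by any number in $[0,1]$.

Let $c>1$. For $y\ge1$, the sites with $|a_k|\le2R$ contribute a tight amount to $\Xi_y$. So \eqref{logsum} and monotonicity in $y$ give $u(z)=N^{1-1/c+o(1)}$. A second use of \eqref{logsum} gives the mass profile $c\,(x-1+1/c)_+$, as claimed. With probability tending to one, $\max_ke_k\le2\log N$, and some site with $|a_k|^2\le\log N$ has $e_k\ge1$. Hence $\max_k|r_k(z)|^2=N^{o(1)}/u(z)$.

Let $c<1$, and let $k(z)$ be the site nearest to $z$. The sites with $|a_k|\le2R$ are tight in number and in inverse separation. Hence those other than $k(z)$ contribute a tight amount to $\Xi_0(z)$, and
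\[
\sum_{k\ne k(z)}e_k\eta_k\le(1+o(1))\log N .
\]
If $u(z)>0$, it follows that $e_{k(z)}\eta_{k(z)}\ge(1/c-1-o(1))\log N$. In particular $u(z)=o(1)$. Now \eqref{logsum} with $\beta=0$ gives $|r_{k(z)}(z)|^2\to1-c$ and the mass profile $1-c+cx$. All other $|r_k(z)|^2$ are bounded by $s$ times a tight variable.

\textbf{Step 2: transfer to the eigenvectors.} Fix a tolerance for the stated limits. Let $\mathcal B_N$ be the event, depending on $A$ and $g$, that some model vector violates it. By Step 1, $\Pp(\mathcal B_N)\to0$. By \eqref{palm}, the conditional probability given $A$ that some eigenvector violates the tolerance is at most
\[
\E_g\Big[\mathbf 1_{\mathcal B_N}\int_{\mathbb D}\varrho\Big].
\]
It remains to show that this tends to zero in probability.

If $c<1$, take a smooth cutoff $\chi\ge\mathbf 1_{\mathbb D}$. By \eqref{lap},
\[
\int_{\mathbb D}\varrho\le\sum_ke_k\chi(a_k)+C\int_{\operatorname{supp}\chi}\mathcal V .
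\]
The first term is bounded in $L^2$. The second tends to zero in $L^1$ by Lemma \ref{lem:V}. This proves the claim for $c<1$.

If $c>1$, repeat the argument for Theorem \ref{thm:main}(iii) with the weights $e_k$. For each $z$ it gives $u(z)/\bar u\to1$ and $u(z)\sum_ke_k\eta_k^2\to1$ in probability. Hence $\min(\varrho(z),1/\pi)\to1/\pi$ in probability. By Proposition \ref{prop:gin}, $\int_{\mathbb D}\rho_1^N\to R^2$ in probability. Therefore
\[
\E_g\Big[\mathbf 1_{\mathcal B_N}\int_{\mathbb D}\varrho\Big]\le\int_{\mathbb D}\rho_1^N-\E_g\Big[\mathbf 1_{\mathcal B_N^c}\int_{\mathbb D}\min(\varrho,1/\pi)\Big]\longrightarrow0
\]
in probability. \qed

\appendix
\section{Facts on matrices and integrals}

\textbf{(A1) Partial Schur decomposition} (see \cite{LZ1,MO,Fy}). Let $A$ be any square matrix and $X=A+\sqrt s\,G$. Write $X_v$ and $A_v$ for the compressions to $v^\perp$. If $\phi\ge0$ does not depend on the phase of $v$, then
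\[
\E\sum_j\phi(\lambda_j,r^{(j)},X_{r^{(j)}})=\int\dd^2z\int\kappa_{A,z}(\dd v)\,\E\big[|\det(X'-z)|^2\,\phi(z,v,X')\big],
\]
where $X'=A_v+\sqrt s\,G$ acts on $v^\perp$.

\medskip\noindent
\textbf{(A2) Duality} (\cite{Gr}; see also \cite[Section 2.4]{LZ2}). For any square matrix $A$ and $Z=\diag(z_1,\dots,z_n)$,
\[
\E\prod_{i=1}^n|\det(A+\sqrt s\,G-z_i)|^2=\int_{\C^{n\times n}}\frac{e^{-\Tr YY^*/s}}{(\pi s)^{n^2}}
\det\begin{bmatrix}A\otimes I-I\otimes Z&-I\otimes Y^*\\ I\otimes Y&A^*\otimes I-I\otimes Z^*\end{bmatrix}\dd Y .
\]

\medskip\noindent
\textbf{(A3) Jacobi's identity.} If $M$ is invertible and $V$ is an isometry, then the compression of $M$ to $(\operatorname{Ran}V)^\perp$ has determinant $\det M\cdot\det(V^*M^{-1}V)$.

\medskip\noindent
\textbf{(A4) Singular values} \cite[Chapter 3]{HJ}. Order singular values increasingly, with $\sigma_k=0$ for $k\le0$. If $M'$ is a compression of $M$ of codimension $j$, then $\sigma_{k-j}(M)\le\sigma_k(M')\le\sigma_{k+j}(M)$. The Weyl and Horn inequalities give
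\[
|\det(1+PYP'Y^*)|\le\prod_j\big(1+\|P\|_\op\|P'\|_\op\,y_j\big).
\]

\medskip\noindent
\textbf{(A5) Unitary integrals.} Let $\dd U$ be the Haar probability measure on $\mathrm U(n)$. In polar coordinates $Y=US^{1/2}$,
\[
\dd Y=\frac{\pi^{n(n+1)/2}}{\prod_{j<n}j!}\,\dd U\,\dd S .
\]
The Harish-Chandra--Itzykson--Zuber formula reads
\[
\int e^{\Tr ZU^*Z^*U}\,\dd U=\Big(\prod_{j<n}j!\Big)\frac{\det(e^{z_i\bar z_j})}{|\Delta(z)|^2}.
\]

\end{document}
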